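# Posterior Beliefs and the Limits of Two-Party Differential Privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two organizations, each holding $n$ records, want to compute a statistic of their combined data by exchanging differentially private messages. A trusted curator could publish any statistic of sensitivity one with constant error. Without a curator, linear error was known to be necessary for some statistics under pure differential privacy, but the known lower bounds under $(\epsilon,\delta)$-differential privacy stop at order $\sqrt n$. We close this gap by treating privacy as a constraint on the posterior beliefs that a conversation can induce. For binary records, the worst-case error is $\Theta(n/(1+e^\epsilon))$, even when $\delta$ is a small constant. Linear error also arises in a natural problem: finding the most common of $d$ attributes is as hard as publishing all $d$ counts, up to a constant factor. Finally, we find the exact asymptotic mean squared error for the Hamming distance, and a two-round protocol that attains it.

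## 1 Introduction

Many useful statistics depend on data held by two organizations that cannot share it. If both trusted a curator, any statistic that moves by at most one when a record changes could be published with error $O(1/\epsilon)$. Without one, they must exchange messages that are themselves differentially private.

McGregor et al. (2010) showed that this can be very costly. Under pure differential privacy with small $\epsilon$, some statistic of two $n$-bit databases requires error of order $n$. But privacy guarantees commonly include a tolerance $\delta>0$, and their argument does not survive it. Their hard databases are codewords that lie far apart. Unless $\delta$ is exponentially small, a party can privately announce which codeword it is near (Dwork and Lei, 2009). For such $\delta$, the strongest lower bounds we know of are of order $\sqrt n$. This leaves open whether approximate privacy removes most of the cost of doing without a curator.

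We show that it does not. Our presentation follows the information design approach of Schmutte and Yoder (2022). They replace a private mechanism with the distribution of posterior beliefs it induces, and show that privacy confines those beliefs to a polytope whose extreme points determine the best achievable value. A conversation between two parties adds a second restriction: every posterior is a product of a belief about one database and a belief about the other. We use restrictions of both kinds to bound all protocols at once, however many rounds they take. An example shows what this delivers.

**Example 1 (Two Hospitals).** Two hospitals each hold $n$ records and have agreed on $\epsilon=1$.

Suppose first that they treat different patients, and each record lists which of $d$ conditions a patient has. They want to know which condition is most common. A curator could name one whose count is within $O(\log d)$ of the largest (McSherry and Talwar, 2007). The obvious substitute is for each hospital to publish all $d$ of its counts with noise, which gives error of order $\sqrt{d\log(1/\delta)}$. This looks wasteful, since they want only one answer and could narrow the search over many rounds. But Theorem 2 shows that, for small $\delta$, no protocol improves on it by more than a constant factor.

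Now suppose that they have tested the same $n$ patients for one condition and want to count their disagreements. In the standard protocol, one hospital sends its bits through randomized response and the other replies with a noisy estimate. The mean squared error is about $0.92n$. Here more conversation does help: if both randomize and each replies to the other, the error falls to about $0.41n$. Theorem 3 shows that this is asymptotically optimal.

Our main result, Theorem 1, concerns the worst case over all statistics of binary records. For every fixed $\epsilon$, some statistic of sensitivity one requires error of order $n/(1+e^\epsilon)$, which randomized response attains. All that $\delta$ can buy is a chance of about $2\delta$ of escaping this bound.

**Related Literature.** The closest work is McGregor et al. (2010); Vadhan (2017, Section 9) surveys the area. Besides the linear bound above, they prove an $\Omega(\sqrt n/\log n)$ bound for the Hamming distance that allows $\delta=o(1/n)$. That proof already uses the facts that posteriors factor and that individual bits remain unpredictable. Their linear bound instead limits the information in a transcript under arbitrary priors, and De (2012) shows that this limit fails under approximate privacy. Haitner et al. (2022) show that beating order $\sqrt n$ for the inner product requires key agreement, even under computational privacy. Kairouz et al. (2015) prove that randomized response is optimal when each party has a single bit. To our knowledge, neither a linear bound under approximate privacy nor the constant for the Hamming distance was known.

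Several ingredients of our proofs come from elsewhere. Lemma 1 is a variant of the max-information bound of Rogers et al. (2016), and Lemma 3 adapts the random two-source extractors of Chor and Goldreich (1988). Theorem 2 combines the disjointness distribution of Bar-Yossef et al. (2004), fingerprinting (Tardos, 2008; Bun et al., 2014), and the duplication of records used by Steinke and Ullman (2016). Its case $\delta=0$ also follows from disjointness and the information bound of McGregor et al. Selection lower bounds for the shuffle and pan-private models (Cheu and Ullman, 2021) do not apply here, because either of our parties could solve their hard instances alone. Theorem 3 uses correlated priors like those of Hadar et al. (2019), and its protocol adds a correction term to the two-sided averaging of He et al. (2024).

Section 2 describes the model, and Section 3 translates it into constraints on posteriors. Sections 4, 5 and 6 apply those constraints to arbitrary statistics, selection, and the Hamming distance. The proofs are collected in Appendix A.

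## 2 Setting

**Data.** Alice holds a database $x\in\mathcal X^n$ and Bob holds $y\in\mathcal X^n$, where $\mathcal X$ is finite. Records are *binary* when $\mathcal X=\{-1,1\}$. Two inputs $(x,y)$ and $(x',y')$ are *adjacent* if they differ in one of the $2n$ records. A statistic has *sensitivity one* if its values at adjacent inputs differ by at most one.

**Protocols and Differential Privacy.** The parties take turns sending messages from countable sets. Each message is drawn from a distribution that depends on the sender's database and the earlier messages. The protocol halts with probability one, and its output is a function of the *transcript* $T$. Grouping the message probabilities by sender, the probability of a transcript $t$ factors as

$$\pi(t\mid x,y)=a_t(x)\,b_t(y).\tag{1}$$

**Definition ($(\epsilon,\delta)$-Differential Privacy).** A protocol is *$(\epsilon,\delta)$-DP* if, for all adjacent inputs,

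$$\sum_t\big(\pi(t\mid x,y)-e^\epsilon\pi(t\mid x',y')\big)_+\le\delta .\tag{2}$$

**The Parties' Objective.** The parties choose the protocol before seeing their data. They want its error to be small at every input.

**Discussion.** Condition (2) is the usual requirement that $\Pr(T\in E\mid x,y)\le e^\epsilon\Pr(T\in E\mid x',y')+\delta$ for every event $E$. It protects each party against a counterpart who follows the protocol but has unlimited computing power. Against computationally bounded parties, secure computation can simulate a curator (Beimel et al., 2008), so our results also measure what cryptography contributes. We do not limit rounds or communication. Priors appear only as tools for proving worst-case bounds.

## 3 Two-Party Protocols as Information Design

Once we fix a prior on $(X,Y)$, a protocol induces a distribution of posteriors whose mean is that prior. With $\delta>0$, privacy does not rule out any single posterior (Pan et al., 2025). It does, however, limit how far posteriors stray from the private region on average.

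**Proposition 1 (Two-Party Privacy as a Constraint on Posteriors).** *Let $T$ be the transcript of an $(\epsilon,\delta)$-DP protocol on random databases $(X,Y)$. The following hold, as do their counterparts for Bob.*

*(i) If $X$ and $Y$ are independent, then they are independent given $T$.*

*(ii) For each $i$, writing $R=(X_{-i},Y)$,*

$$E\sum_{z\in\mathcal X}\big(\Pr(X_i=z\mid R,T)-e^\epsilon\Pr(X_i=z\mid R)\big)_+\le\delta .$$

*(iii) Suppose that the $2n$ records are binary and independent, each with prior odds in $[e^{-\kappa},e^{\kappa}]$. Let*

$$p=\frac1{1+e^{\epsilon+\kappa}},\qquad \mu_i=\min_{b=\pm1}\Pr(X_i=b\mid X_{<i},T),\qquad D_i=\Big(1-\frac{\mu_i}{p}\Big)_+ .$$

*Then $E D_i\le\delta$.*

When $\delta=\kappa=0$, part (iii) confines the posterior about each bit to $[p,1-p]$. This interval is the one-bit case of Schmutte and Yoder's polytope. Its endpoints are the beliefs induced by *randomized response*, which flips each bit independently with probability $p$. As in concavification (Kamenica and Gentzkow, 2011), comparing a function with its chord turns this constraint into a bound on value.

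**Corollary 1 (Residual Uncertainty).** *In the setting of Proposition 1(iii), let $\psi:[0,1/2]\to\mathbb R$ be concave and nondecreasing. Then*

$$\psi(\mu_i)\ge(1-D_i)\psi(p)+D_i\psi(0),\qquad\text{and so}\qquad E\psi(\mu_i)\ge(1-\delta)\psi(p)+\delta\psi(0).$$

We apply Corollary 1 to entropy in Section 4, and to the logarithm of the variance in Section 6.

## 4 Arbitrary Statistics of Binary Records

In this section, records are binary and $p=1/(1+e^\epsilon)$.

### 4.1 What Can Always Be Achieved?

A curator would publish $\lfloor f\rfloor$ plus two-sided geometric noise (Ghosh et al., 2012). Two parties can imitate the curator in two simple ways.

**Proposition 2 (Benchmark Protocols).** *Let $f$ have sensitivity one.*

*(i) Some $(\epsilon,0)$-DP protocol has expected error at most $pn+1+1/\epsilon$ at every input.*

*(ii) For $\delta\le1/2$, some $(\epsilon,\delta)$-DP protocol produces the curator's output with probability $2\delta$.*

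### 4.2 Can Approximate Privacy Do Better?

For some statistics, neither benchmark can be substantially improved.

**Theorem 1 (Linear Error under Approximate Privacy).** *For each $\gamma\in(0,1)$ there is a $c>0$ such that the following holds for every $\epsilon>0$ and all $n\ge n_0(\gamma,\epsilon)$. There is a statistic $f$ of sensitivity one such that, for every $\delta\in[0,1/2]$, every $(\epsilon,\delta)$-DP protocol has an input $(x,y)$ at which*

$$\Pr\Big(|\mathrm{output}-f(x,y)|\le \frac{c\,n}{1+e^\epsilon}\Big)\le2\delta+\gamma .$$

The constant $c$ does not depend on $\epsilon$. So if we require success with probability $2/3$, the worst-case error is $\Theta(n/(1+e^\epsilon))$ for every fixed $\delta<1/3$.

The obstacle to proving this is that a statistic of sensitivity one varies by only about $\sqrt n$ under a product prior. Hard inputs must therefore be correlated, but Proposition 1(iii) needs independence. We get around this by applying the privacy constraint only under the uniform prior. Let $H$ denote binary entropy in nats, and let $\alpha_t$ and $\beta_t$ be the posteriors about $X$ and $Y$ after transcript $t$.

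**Lemma 1 (Posteriors Are Spread Out).** *Let the prior be uniform, let $\eta\in(0,1)$, and let $h=\eta H(p)/2$. For every $(\epsilon,\delta)$-DP protocol,*

$$\Pr\big(\alpha_T(X)>e^{-hn}\big)\le\frac{\delta}{1-\eta}+\frac{2}{h^2n},$$

*and likewise for $\beta_T(Y)$.*

Now scatter several sparse random sets through the space of inputs. They are sparse enough that most of their points lie far apart, so $f$ can take a different value on each set. But they are dense enough that every product of two spread-out beliefs gives each set nearly its fair share of probability. By Bayes' rule, a transcript that induces such a belief is nearly as likely when the input comes from any one of the sets as it is under the uniform prior. These transcripts have total probability at least about $1-2\delta$, and they cannot tell the sets apart.

## 5 Selection and the Largest Count

The statistic in Theorem 1 is built at random. With longer records, linear error appears in one of the most familiar problems in private data analysis.

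Let $\mathcal X=\{0,1\}^d$, and let $N_j$ be the number of the $2n$ records that have attribute $j$. The *largest count* problem is to estimate $\max_jN_j$, which has sensitivity one. The *selection* problem is to output an attribute $J$, with error $\max_jN_j-N_J$. For either problem, the *optimal error* is the infimum of the bounds that an $(\epsilon,\delta)$-DP protocol can meet with probability at least $2/3$ at every input.

**Theorem 2 (Selection Is as Hard as Publishing Every Count).** *There are absolute constants $c,C>0$ such that, if $d\ge C$, $0<\epsilon\le1$ and $0\le\delta\le c/n^2$, the optimal error for both problems lies between $c\Lambda$ and $C\Lambda$, where*

$$\Lambda=\min\Big\{n,\ \frac{\sqrt{d\ln(1/\delta)}}{\epsilon},\ \frac d\epsilon\Big\}.$$

In particular, when $d\ge\max\{C,n^2\}$, the largest count requires error of order $n$. Some restriction on $\delta$ is needed here, since for constant $\delta$ each party could publish a random sample of its records.

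For intuition, suppose that each attribute appears in only one party's database. Proposition 1(ii) limits how much the transcript can reveal about any one record. Summing over records shows that it reveals little about whether a typical attribute is held by all of that party's records or by none. The factorization (1) then implies that the transcript also fails to notice an attribute held by all records of *both* parties. Such an attribute would be the clear winner.

## 6 The Hamming Distance and Randomized Response

We return to binary records. The Hamming distance between $x$ and $y$ equals $(n-\langle x,y\rangle)/2$. Let $\mathcal R_n(\epsilon,\delta)$ be the infimum, over $(\epsilon,\delta)$-DP protocols, of the worst-case mean squared error for this distance.

**Theorem 3 (Optimality of Two-Sided Randomized Response).** *For every $\epsilon>0$ and every sequence $\delta_n\to0$,*

$$\lim_{n\to\infty}\frac{\mathcal R_n(\epsilon,\delta_n)}{n}=\frac{1}{4\big(\cosh^4(\epsilon/2)-1\big)}.$$

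*The limit is attained by an $(\epsilon,0)$-DP protocol with two rounds of simultaneous messages.*

The one-sided protocol of Example 1 gives the same expression with $\cosh^2$ in place of $\cosh^4$. The lower bound rests on the following lemma.

**Lemma 2 (Posterior Variance of the Inner Product).** *In the setting of Proposition 1(iii), let $v=\cosh^{-2}((\epsilon+\kappa)/2)$. For each $\eta\in(0,1]$,*

$$E\operatorname{Var}\big(\langle X,Y\rangle\mid T\big)\ge n\big[(v+\eta)^{2(1-\delta)}\eta^{2\delta}-3\eta\big].$$

One might hope to gain by having Alice reveal some directions of her database precisely while Bob reveals the complementary ones. Lemma 2 rules this out. Privacy bounds the determinant of each party's posterior covariance from below. For given determinants, the trace of the product of the two covariances is as small as possible when both are multiples of the identity, as they are under randomized response.

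## 7 Conclusion

Allowing $\delta>0$ does not make a trusted curator dispensable. In the worst case, two parties do no better than randomized response, up to a constant factor. For selection, they do no better than publishing every count. For the Hamming distance, conversation helps, but two rounds exhaust its value.

Some questions remain. Theorem 1 determines the worst-case error only up to a constant, and its statistic is not explicit. The statistic in Theorem 2 is explicit but needs long records. We do not know whether a familiar statistic of binary records, such as edit distance, requires linear error.

## References

Bar-Yossef, Z., T. S. Jayram, R. Kumar, and D. Sivakumar (2004): "An Information Statistics Approach to Data Stream and Communication Complexity," *JCSS*, 68.

Beimel, A., K. Nissim, and E. Omri (2008): "Distributed Private Data Analysis: Simultaneously Solving How and What," *CRYPTO*.

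Bun, M., J. Ullman, and S. Vadhan (2014): "Fingerprinting Codes and the Price of Approximate Differential Privacy," *STOC*.

Cheu, A. and J. Ullman (2021): "The Limits of Pan Privacy and Shuffle Privacy for Learning and Estimation," *STOC*.

Chor, B. and O. Goldreich (1988): "Unbiased Bits from Sources of Weak Randomness and Probabilistic Communication Complexity," *SIAM J. Comput.*, 17.

De, A. (2012): "Lower Bounds in Differential Privacy," *TCC*.

Dwork, C. and J. Lei (2009): "Differential Privacy and Robust Statistics," *STOC*.

Ghazi, B., R. Kumar, and P. Manurangsi (2021): "On Avoiding the Union Bound When Answering Multiple Differentially Private Queries," *COLT*.

Ghosh, A., T. Roughgarden, and M. Sundararajan (2012): "Universally Utility-Maximizing Privacy Mechanisms," *SIAM J. Comput.*, 41.

Hadar, U., J. Liu, Y. Polyanskiy, and O. Shayevitz (2019): "Communication Complexity of Estimating Correlations," *STOC*.

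Haitner, I., N. Mazor, J. Silbak, and E. Tsfadia (2022): "On the Complexity of Two-Party Differential Privacy," *STOC*.

He, Y., K. Wang, W. Zhang, X. Lin, and Y. Zhang (2024): "Common Neighborhood Estimation over Bipartite Graphs under Local Differential Privacy," *Proc. ACM Manag. Data*.

Kairouz, P., S. Oh, and P. Viswanath (2015): "Secure Multi-Party Differential Privacy," *NeurIPS*.

Kamenica, E. and M. Gentzkow (2011): "Bayesian Persuasion," *American Economic Review*, 101.

McGregor, A., I. Mironov, T. Pitassi, O. Reingold, K. Talwar, and S. Vadhan (2010): "The Limits of Two-Party Differential Privacy," *FOCS*.

McSherry, F. and K. Talwar (2007): "Mechanism Design via Differential Privacy," *FOCS*.

Pan, Y., Z. S. Wu, H. Xu, and S. Zheng (2025): "Differentially Private Bayesian Persuasion," *WWW*.

Rogers, R., A. Roth, A. Smith, and O. Thakkar (2016): "Max-Information, Differential Privacy, and Post-Selection Hypothesis Testing," *FOCS*.

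Schmutte, I. M. and N. Yoder (2022): "Information Design for Differential Privacy," *EC*.

Steinke, T. and J. Ullman (2016): "Between Pure and Approximate Differential Privacy," *J. Privacy and Confidentiality*, 7.

Tardos, G. (2008): "Optimal Probabilistic Fingerprint Codes," *JACM*, 55.

Vadhan, S. (2017): "The Complexity of Differential Privacy," in *Tutorials on the Foundations of Cryptography*, Springer.

## Appendix A: Proofs

*Notation.* We write $|\alpha|$ for the total mass of a nonnegative vector $\alpha$, $\operatorname{dist}$ for Hamming distance, and $\operatorname{TV}$ for total variation distance. Transcripts of probability zero are ignored.

### Constraints on Posteriors

**Proof of Proposition 1 (Two-Party Privacy as a Constraint on Posteriors).**

(i) By (1), the posterior probability of $(x,y)$ is proportional to $[\Pr(X=x)a_t(x)]\,[\Pr(Y=y)b_t(y)]$.

(ii) Condition on $R$. Let $q(z)=\Pr(X_i=z\mid R)$, and let $\pi_z$ be the law of $T$ when $X_i=z$. By Bayes' rule, convexity and (2), the conditional expectation equals

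$$\sum_zq(z)\sum_t\Big(\pi_z(t)-e^\epsilon\sum_{z'}q(z')\pi_{z'}(t)\Big)_+\le\sum_{z,z'}q(z)q(z')\sum_t\big(\pi_z(t)-e^\epsilon\pi_{z'}(t)\big)_+\le\delta .$$

(iii) Condition on $X_{<i}$. Let $q_b=\Pr(X_i=b)$, and let $\pi_b$ be the law of $T$ given $X_{<i}$ and $X_i=b$. The remaining records are independent of $X_i$, so (2) and convexity give $\sum_t(\pi_b(t)-e^\epsilon\pi_{-b}(t))_+\le\delta$. Since $D_i=\big((1-\mu_i)-e^{\epsilon+\kappa}\mu_i\big)_+$ and $e^\kappa q_{-b}\ge q_b$,

$$E[D_i\mid X_{<i}]=\sum_{b}\sum_t\big(q_b\pi_b(t)-e^{\epsilon+\kappa}q_{-b}\pi_{-b}(t)\big)_+\le\sum_bq_b\,\delta=\delta.\qquad\square$$

**Proof of Corollary 1 (Residual Uncertainty).** If $\mu_i\ge p$, then $D_i=0$ and the first inequality follows from monotonicity. Otherwise $\mu_i=(1-D_i)p$, and it follows from concavity. For the second, take expectations and use $\psi(0)\le\psi(p)$. $\square$

### Arbitrary Statistics

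**Proof of Proposition 2 (Benchmark Protocols).** The statistic $\lfloor f\rfloor$ has sensitivity one. Adding integer noise $\zeta$ with $\Pr(\zeta=k)\propto e^{-\epsilon|k|}$ makes it $(\epsilon,0)$-DP, and $E|\zeta|=1/\sinh\epsilon\le1/\epsilon$.

(i) Alice sends $\tilde x$ by randomized response, and Bob replies with $\lfloor f(\tilde x,y)\rfloor+\zeta$. Each party's data enters only through one $(\epsilon,0)$-DP message. The error is at most $\operatorname{dist}(x,\tilde x)+1+|\zeta|$.

(ii) The parties draw a public coin. With probability $\delta$, Alice sends $x$ and Bob replies with $\lfloor f(x,y)\rfloor+\zeta$. With probability $\delta$, they exchange roles. Otherwise they stop. Each party has $(\epsilon,0)$-DP outside one branch of probability $\delta$. $\square$

**Proof of Lemma 1 (Posteriors Are Spread Out).** By the chain rule, $-\ln\alpha_T(X)=\sum_iL_i$, where $L_i$ is minus the log of the probability of the realized $X_i$ given $(X_{<i},T)$. Given $(X_{<i},T)$, the variable $L_i$ has mean $H(\mu_i)$ and second moment at most $2\max_{u\in(0,1]}u\ln^2u<2$. Hence $\sum_i(L_i-H(\mu_i))$ is a sum of martingale differences with variance at most $2n$.

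Let $\bar D=n^{-1}\sum_iD_i$. Corollary 1 gives $\sum_iH(\mu_i)\ge nH(p)(1-\bar D)$. By Markov's inequality, $\Pr(\bar D>1-\eta)\le\delta/(1-\eta)$. Outside that event, $\sum_iH(\mu_i)\ge2hn$. So $\sum_iL_i<hn$ requires the martingale to fall below $-hn$, which has probability at most $2/(h^2n)$ by Chebyshev's inequality. $\square$

**Lemma 3 (Sets That Spread-Out Beliefs Cannot Detect).** *For each $\eta\in(0,1)$ there is a $\sigma>0$ with the following property. Fix $p\in(0,1/2)$ and $K\in\mathbb N$, and let*

$$h=\eta H(p)/2,\qquad s=\lfloor e^{hn}\rfloor,\qquad q=e^{-hn/2},\qquad r=2\sigma pn.$$

*For all large $n$, there are sets $G_1,\dots,G_K\subseteq\{-1,1\}^{2n}$ such that, for each $j$:*

*(i) $(1-\eta)q4^n\le|G_j|\le(1+\eta)q4^n$.*

*(ii) All but an $\eta$ fraction of the points of $G_j$ are at distance more than $r$ from $\bigcup_{l\ne j}G_l$.*

*(iii) If $\alpha,\beta:\{-1,1\}^n\to[0,1/s]$ each have mass at most one, then $\sum_{(x,y)\in G_j}\alpha(x)\beta(y)\ge q(|\alpha||\beta|-\eta)$.*

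*Proof.* Choose $\sigma\in(0,1)$ with $3\sigma\ln(e/\sigma)\le\eta/16$. We have $H(u)\le u\ln(e/u)$ and $H(p)\ge p\ln(1/p)\ge p\ln2$. Therefore

$$H(\sigma p)\le\sigma p\ln(1/p)+\sigma p\ln(e/\sigma)\le3\sigma\ln(e/\sigma)H(p)\le h/8 .$$

So a ball of radius $r$ in $\{-1,1\}^{2n}$ contains at most $e^{2nH(\sigma p)}\le e^{hn/4}$ points.

Put each point in each $G_j$ independently with probability $q$. We show that each property holds with probability tending to one.

Property (i) follows from Chebyshev's inequality, since $q4^n\to\infty$.

For (ii), the expected number of points of $G_j$ within distance $r$ of another set is at most $q4^n\cdot Kqe^{hn/4}=o(q4^n)$. Apply Markov's inequality and (i).

For (iii), the admissible vectors form a polytope whose extreme points are $\mathbf 1_A/s$ with $|A|\le s$. The inequality is affine in each of $\alpha$ and $\beta$. It therefore suffices to show that

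$$|G_j\cap(A\times B)|\ge q|A||B|-\eta qs^2\quad\text{whenever }|A|,|B|\le s .$$

By the Chernoff bound, this fails for a given pair with probability at most $\exp(-\eta^2qs^2/2)$. There are at most $(2^n+1)^{2s}$ pairs, and $qs/n\to\infty$. A union bound completes the proof. $\square$

**Proof of Theorem 1 (Linear Error under Approximate Privacy).** Let $\eta=\gamma/6$ and $K=\lceil1/\eta\rceil$, and take the sets from Lemma 3. Let $G_j'$ consist of the points of $G_j$ at distance more than $r$ from the other sets. For $z=(x,y)$, define

$$f(z)=\min_{j}\ \min_{z'\in G_j'}\Big\{\frac{jr}K+\operatorname{dist}(z,z')\Big\}.$$

This statistic has sensitivity one, and it equals $jr/K$ on $G'_j$.

Fix an $(\epsilon,\delta)$-DP protocol. Let $P_0$ be the law of $T$ under the uniform prior, and let $P_j$ be its law when the input is uniform on $G_j$. Obtain $\tilde\alpha_t$ and $\tilde\beta_t$ from the uniform-prior posteriors by setting entries above $1/s$ to zero, and let $g(t)=|\tilde\alpha_t||\tilde\beta_t|$.

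Since $\delta\le1/2$ and $\eta\le1/6$, the bound in Lemma 1 is at most $\delta+\eta$ for large $n$. Hence

$$E_{P_0}\,g\ge E_{P_0}\big[|\tilde\alpha_T|+|\tilde\beta_T|-1\big]\ge1-2\delta-2\eta .$$

By Proposition 1(i) and Bayes' rule, $\pi(t\mid x,y)=4^nP_0(t)\alpha_t(x)\beta_t(y)$. Parts (i) and (iii) of Lemma 3 then give

$$P_j(t)\ge\frac{4^nP_0(t)}{|G_j|}\sum_{(x,y)\in G_j}\tilde\alpha_t(x)\tilde\beta_t(y)\ge P_0(t)\frac{(g(t)-\eta)_+}{1+\eta}\ge P_0(t)\big(g(t)-2\eta\big).$$

Let $E_j$ be the set of transcripts whose output is within $r/(3K)$ of $jr/K$. These sets are disjoint, so

$$\frac1K\sum_j\big(1-P_j(E_j)\big)\ge E_{P_0}\,g-\frac1K-2\eta\ge1-2\delta-5\eta .$$

Thus $P_j(E_j)\le2\delta+5\eta$ for some $j$. By Lemma 3(ii), conditioning the input to lie in $G_j'$ changes this probability by at most $\eta$. So at some input in $G_j'$, the output is within $r/(3K)$ of $f$ with probability at most $2\delta+\gamma$. The theorem follows with $c=2\sigma/(3K)$. $\square$

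### Selection and the Largest Count

We view a database of $m$ records as an $m\times d$ matrix. Define a distribution $\nu$ on columns $u\in\{0,1\}^m$ as follows. The number of ones is $w$ with probability $\nu_w$, and their positions are uniformly random. For $0<w<m$ we set

$$\nu_w=\frac1{8\sqrt{w(m-w)}},$$

and $\nu_0=\nu_m$ share the remaining mass. By convexity,

$$\sum_{0<w<m}\frac1{\sqrt{w(m-w)}}\le\int_0^m\frac{dw}{\sqrt{w(m-w)}}=\pi,$$

so $\nu_0=\nu_m>1/4$. For a column $u$ with $w$ ones, define the scores

$$\xi_i(u)=\begin{cases}1/(w\nu_w),&u_i=1,\\-1/((m-w)\nu_w),&u_i=0.\end{cases}$$

**Lemma 4 (A Fingerprinting Prior).** *Under $\nu$:*

*(i) $\sum_i\xi_i=\mathbf 1\{w=m\}/\nu_m-\mathbf 1\{w=0\}/\nu_0$.*

*(ii) $E[\xi_i\mid u_{-i}]=0$.*

*(iii) $|\xi_i|\le8\sqrt m$ and $E\xi_i^2\le34$.*

*Proof.* (i) The sum equals $(\mathbf 1\{w>0\}-\mathbf 1\{w<m\})/\nu_w$.

(ii) Suppose that $u_{-i}$ has $w$ ones. Multiplying probability by score, its two completions contribute $1/\big((w+1)\binom m{w+1}\big)$ and $-1/\big((m-w)\binom mw\big)$. These cancel.

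(iii) The first bound is immediate from the definitions. For the second,

$$E\xi_i^2=\frac1m\sum_{w>0}\frac1{w\nu_w}+\frac1m\sum_{w<m}\frac1{(m-w)\nu_w}\le\sum_{0<w<m}\frac8{\sqrt{w(m-w)}}+\frac8{m^2}\le8\pi+8.\qquad\square$$

Now define a prior on inputs. Independently for each attribute $j$, choose an *owner* $O_j$ uniformly from the two parties. The owner's $j$th column is drawn from $\nu$, and the other party's is zero.

For $a,b\in\{0,1\}$, let $P_{ab}^{j,o}$ be the law of $T$ when Alice's $j$th column is constantly $a$, Bob's is constantly $b$, and the other columns are drawn from the prior given $O_{-j}=o$. Let $P^j_{ab}$ be its average over $o$.

**Lemma 5 (Few Attributes Are Revealed).** *For every $(\epsilon',\delta')$-DP protocol with $m$ records per party and every $\lambda\in(0,1/(8\sqrt m)]$,*

$$\frac1d\sum_j\operatorname{TV}(P^j_{11},P^j_{00})\le4m\Big[\frac{\epsilon'+1}{\lambda d}+34\lambda+8\sqrt m\,\delta'\Big].$$

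*Proof.* Given $O_{-j}=o$, the parties' other columns are independent. So (1) implies that $P^{j,o}_{11}P^{j,o}_{00}=P^{j,o}_{10}P^{j,o}_{01}$ at every transcript. For $r,r'\ge0$ we have $(1-rr')_+\le(1-r)_++(1-r')_+$. Apply this to the ratios $P^{j,o}_{10}/P^{j,o}_{00}$ and $P^{j,o}_{01}/P^{j,o}_{00}$, take expectations under $P^{j,o}_{00}$, and average over $o$. This gives

$$\operatorname{TV}(P^j_{11},P^j_{00})\le\Delta^A_j+\Delta^B_j,$$

where $\Delta_j^A=E_o\operatorname{TV}(P^{j,o}_{10},P^{j,o}_{00})$ and $\Delta_j^B=E_o\operatorname{TV}(P^{j,o}_{01},P^{j,o}_{00})$. By symmetry, it suffices to show that the average of $\Delta^A_j$ is at most half the claimed bound.

Let $\phi_j$ be the indicator that $P^{j,o}_{10}(T)>P^{j,o}_{00}(T)$, evaluated at $o=O_{-j}$. Let $\xi_{ij}$ be the $i$th score of Alice's $j$th column, and let

$$Z_i=\sum_{j:\,O_j=\text{Alice}}\phi_j\,\xi_{ij}.$$

Alice owns each attribute with probability $1/2$, so Lemma 4(i) gives

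$$\sum_{i=1}^mEZ_i=\frac12\sum_j\Delta_j^A.\tag{3}$$

Fix $i$ and condition on $O$ throughout. Let $R=(X_{-i},Y)$. Define $\tilde Z_i$ like $Z_i$, keeping $T$ but redrawing record $i$ from its prior distribution given $R$. Given $(R,T)$, the $\phi_j$ are fixed, and the redrawn scores are independent with mean zero by Lemma 4(ii). Since $e^u\le1+u+u^2$ for $|u|\le1$,

$$E\big[e^{\lambda\tilde Z_i}\mid R,T\big]\le\prod_{j:\,O_j=\text{Alice}}\big(1+\lambda^2E[\xi_{ij}^2\mid R]\big).$$

The $j$th factor depends only on column $j$, so the factors are independent. By Lemma 4(iii), $Ee^{\lambda\tilde Z_i}\le e^{34\lambda^2d}$.

Let $\tau=\epsilon'/\lambda+34\lambda d$. The function $(Z_i-\tau)_+$ takes values in $[0,8\sqrt m\,d]$. Proposition 1(ii) and the inequality $u_+\le e^{\lambda u}/\lambda$ give

$$EZ_i\le\tau+e^{\epsilon'}E(\tilde Z_i-\tau)_++8\sqrt m\,d\,\delta'\le\frac{\epsilon'+1}\lambda+34\lambda d+8\sqrt m\,d\,\delta' .$$

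Average over $O$ and substitute in (3). $\square$

**Proof of Theorem 2 (Selection Is as Hard as Publishing Every Count).**

*Upper bound.* For $\epsilon\le1$, a single party can release $d$ counts with expected maximum error $O(d/\epsilon)$ under $(\epsilon,0)$-DP (Steinke and Ullman, 2016). For $0<\delta\le1/2$, it can do so with expected maximum error $O(\sqrt{d\ln(1/\delta)}/\epsilon)$ under $(\epsilon,\delta)$-DP (Ghazi et al., 2021). Each party publishes its counts, rounded to integers, using the better method. The output is the maximum, or a maximizer, of their sum. Markov's inequality gives success probability $2/3$. Error $2n$ is trivially achievable.

*Lower bound.* Let $c_0=10^{-6}$, and suppose that $d\ge1/c_0$ and $\delta\le10^{-4}/n^2$. Set

$$\ell=\min\Big\{\tfrac14\ln\tfrac1\delta,\ c_0d\Big\},\qquad k=\min\{n,\lfloor\ell/\epsilon\rfloor\},\qquad m=\Big\lfloor\min\big\{n/k,\sqrt{c_0d/\ell}\big\}\Big\rfloor .$$

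All three are at least one. Moreover, $mk\le n$ and

$$mk\ge\tfrac12\min\big\{n,\sqrt{c_0d\ell}/(2\epsilon)\big\}=\Omega(\Lambda).$$

Given an $(\epsilon,\delta)$-DP protocol, build one for $m$ records per party by repeating each record $k$ times and padding with zero records. By group privacy, it is $(\epsilon',\delta')$-DP with $\epsilon'=k\epsilon\le\ell$ and $\delta'=ke^{k\epsilon}\delta\le k\delta^{3/4}$. Lemma 5 with $\lambda=1/(1000m)$ gives

$$\frac1d\sum_j\operatorname{TV}(P^j_{11},P^j_{00})\le8000\,\frac{m^2\ell}d+0.136+32(n^2\delta)^{3/4}\le0.008+0.136+0.032<\frac15 .\tag{4}$$

For the inputs behind $P^j_{00}$, every count is at most $mk$. For those behind $P^j_{11}$, we have $N_j=2mk$, and every other count is at most $mk$.

Suppose that the protocol estimates the largest count with error less than $mk/2$, with probability at least $2/3$. Then $\operatorname{TV}(P^j_{11},P^j_{00})\ge1/3$ for every $j$, contradicting (4).

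Suppose instead that it selects with error less than $mk$, with probability at least $2/3$. Then $P^j_{11}(J=j)\ge2/3$. But $P^j_{00}$ is the law of $T$ under the prior, conditioned on an event of probability $\nu_0>1/4$. So $P^j_{00}(J=j)\le4\Pr(J=j)$. The average in (4) is then at least $2/3-4/d$, again a contradiction. $\square$

### The Hamming Distance

**Proof of Lemma 2 (Posterior Variance of the Inner Product).** Let $A$ and $B$ be the covariance matrices of $X$ and $Y$ given $T$, and let $\bar x$ and $\bar y$ be their posterior means. By Proposition 1(i),

$$\operatorname{Var}(\langle X,Y\rangle\mid T)=\operatorname{tr}(AB)+\bar y^\top A\bar y+\bar x^\top B\bar x\ge\operatorname{tr}(AB).$$

Let $A_\eta=A+\eta I$ and $B_\eta=B+\eta I$. Both $\operatorname{tr}A$ and $\operatorname{tr}B$ are at most $n$. The AM–GM inequality for the eigenvalues of $A_\eta^{1/2}B_\eta A_\eta^{1/2}$ then gives

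$$\operatorname{tr}(AB)\ge\operatorname{tr}(A_\eta B_\eta)-3\eta n\ge n(\det A_\eta\det B_\eta)^{1/n}-3\eta n.\tag{5}$$

By successive Schur complements, $\det A_\eta=\prod_i\sigma_i$, where $\sigma_i$ is the minimum of $z^\top A_\eta z$ over vectors with $z_i=1$ and $z_j=0$ for $j>i$. For any such vector, $|z|^2\ge1$ and

$$z^\top Az=\operatorname{Var}(\langle z,X\rangle\mid T)\ge E\big[\operatorname{Var}(X_i\mid X_{<i},T)\mid T\big]=E[4\mu_i(1-\mu_i)\mid T].$$

Let $\psi(\mu)=\ln(\eta+4\mu(1-\mu))$, which is concave and nondecreasing on $[0,1/2]$. Jensen's inequality gives $\ln\sigma_i\ge E[\psi(\mu_i)\mid T]$. Since $4p(1-p)=v$, Corollary 1 yields

$$\frac1nE\ln\det A_\eta\ge(1-\delta)\ln(v+\eta)+\delta\ln\eta .$$

The same bound holds for $B_\eta$. Take expectations in (5) and apply Jensen's inequality to the exponential. $\square$

**Proof of Theorem 3 (Optimality of Two-Sided Randomized Response).** Let $S=\langle x,y\rangle$ and $\omega=\cosh^{-4}(\epsilon/2)$. It suffices to show that the optimal mean squared error for $S$ is $(1+o(1))\,n\omega/(1-\omega)$.

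*Upper bound.* Let $\epsilon_2=n^{-1/4}$ and $\epsilon_1=\epsilon-\epsilon_2$. In the first round, the parties exchange $\tilde x$ and $\tilde y$, obtained by randomized response with parameter $\epsilon_1$. In the second, Alice sends $\langle x,\tilde y\rangle$ and Bob sends $\langle\tilde x,y\rangle$, each with two-sided geometric noise of parameter $\epsilon_2/2$. These inner products have sensitivity two in the sender's data, so the protocol is $(\epsilon,0)$-DP by composition.

Let $\theta=\tanh(\epsilon_1/2)$, and write $\hat x=\tilde x/\theta=x+\xi$ and $\hat y=\tilde y/\theta=y+\zeta$. The coordinates of $\xi$ and $\zeta$ are independent, with mean zero and variance $s=\sinh^{-2}(\epsilon_1/2)$. With $b=s/(1+2s)$, consider

$$(1-b)\big(\langle\hat x,y\rangle+\langle x,\hat y\rangle\big)+(2b-1)\langle\hat x,\hat y\rangle=S+b\langle\xi,y\rangle+b\langle x,\zeta\rangle+(2b-1)\langle\xi,\zeta\rangle .$$

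The three error terms are uncorrelated. So at every input, the mean squared error is

$$n\big(2b^2s+(2b-1)^2s^2\big)=\frac{ns^2}{1+2s}=\frac n{\cosh^4(\epsilon_1/2)-1}.$$

The parties compute this estimate from the noisy second-round messages, which adds $O(\sqrt n)$ to the mean squared error.

*Lower bound.* Let $\hat S$ be the output of an $(\epsilon,\delta_n)$-DP protocol with worst-case mean squared error $V$. We may assume that $V\le n\omega/(1-\omega)$. For $\rho\in[0,n^{-1/4}]$, consider the prior

$$P_\rho(x,y)=\prod_i\frac{1+\rho x_iy_i}4,$$

and let $M_\rho=E_\rho\operatorname{Var}_\rho(S\mid T)$.

We can generate this prior by drawing uniform signs $W_i$, and then drawing $X_i$ and $Y_i$ independently with mean $\sqrt\rho\,W_i$. Given $W$, Lemma 2 applies with $\kappa=O(n^{-1/8})$. Take $\eta=\max\{\delta_n,1/n\}$, so that $\eta\to0$ and $\eta^{2\delta_n}\to1$. Then, uniformly over $\rho$ and over protocols,

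$$M_\rho\ge E_\rho\operatorname{Var}_\rho(S\mid T,W)\ge(\omega-o(1))\,n.\tag{6}$$

The bias $\beta(\rho)=E_\rho(\hat S-S)$ is a polynomial in $\rho$, and it is bounded by $\sqrt V=O(\sqrt n)$ on this interval. By the mean value theorem, some $\rho$ in the interval has $|\beta'(\rho)|=O(n^{3/4})$. Fix this $\rho$, and write

$$M=M_\rho,\qquad U=\hat S-E_\rho[S\mid T],\qquad Q=E_\rho[S\mid T]-n\rho.$$

Since $\partial_\rho\ln P_\rho=(S-n\rho)/(1-\rho^2)$,

$$(1-\rho^2)\beta'(\rho)=E_\rho[(\hat S-S)(S-n\rho)]=E_\rho[UQ]-M .$$

We also have $E_\rho U^2\le V-M$ and $E_\rho Q^2=n(1-\rho^2)-M\le n-M$. In particular, $M\le n$. By the Cauchy–Schwarz inequality,

$$(V-M)(n-M)\ge\big(E_\rho[UQ]\big)^2\ge M^2-o(n^2).$$

This rearranges to $V(n-M)\ge Mn-o(n^2)$. Substituting (6) on both sides gives $V\ge(1-o(1))\,n\omega/(1-\omega)$. $\square$
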